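\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath,enumitem}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bk}{{\boldsymbol k}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Spec}{Spec}
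\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\begin{abstract}
We show that a regular arithmetic variety carries, for every large multiple of
a very ample divisor, a vector bundle which is Ulrich on all fibres at once,
including the reducible and the non-reduced ones.
\end{abstract}

\title{Ulrich bundles on arithmetic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ulrich bundles, arithmetic varieties, Chow forms, degenerate fibres}
\subjclass[2020]{14J60; 14G40; 13C14; 16G20}

\maketitle

Let $X$ be a flat projective scheme of relative dimension $n$ over a Noetherian
ring $R$, and let $H$ be a very ample divisor on $X$. We call a non-zero vector
bundle $\cE$ on $X$ \emph{Ulrich} for $H$ if all cohomology modules of
$\cE(-H),\dots,\cE(-nH)$ are zero. When $R$ is a field this is the usual
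notion, surveyed in \cite{Bea18}. In general it amounts, by base change, to
asking that $\cE$ be Ulrich on each fibre. Over a field, an Ulrich bundle
expresses a power of the Chow form of $X$ as a determinant of linear forms in
the Pl\"ucker coordinates, see \cite{ESW03}.

The existence problem raised in \cite{ESW03} has mostly been studied over
fields. Ulrich sheaves exist on complete intersections \cite{HUB91}, and on
curves and Veronese varieties \cite{ESW03}. On the other hand, Anghel
\cite{Ang26} found smooth polarized complex surfaces having none, and Lopez
\cite{Lop26} gave examples in higher dimension. So a general statement must
allow multiples of $H$. For large multiples, Ulrich bundles on smooth surfaces
were constructed by Coskun and Huizenga \cite{CH20} over the complex numbers,
and by Pine \cite{Pin26} in positive characteristic. In higher dimension
\cite{Pin26} provides weakly Ulrich bundles.

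Knowing the answer over fields does not give the answer over $\ZZ$. An Ulrich
bundle on the generic fibre spreads out only away from a finite set of primes,
over which one has no control. Accordingly, the determinant it provides is a
power of the Chow form times some unknown integer. To make this integer a unit
one needs Ulrich bundles on the degenerate fibres too, and they must all come
from a single bundle on $X$.

\medskip

The purpose of this note is to solve the problem, for large multiples of $H$,
on regular arithmetic varieties of any dimension. Nothing is assumed about the
bad fibres. To our knowledge, no general existence result of this kind is
available in the literature.

\medskip

Here is the precise setting. From now on $R$ is a ring of $S$-integers in a
global field. So $R$ is obtained from the ring of integers of a number field by
inverting finitely many primes, or it is the coordinate ring of a smooth
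connected affine curve over a finite field. The scheme $X$ is connected and
regular, it is flat and projective over $R$ of relative dimension $n\ge 1$, and
$H$ is very ample.

\begin{thm}\label{main}
There is an integer $q_0$ such that, for every $q\ge q_0$, the scheme $X$
carries an Ulrich bundle for $qH$.
\end{thm}

We deduce a determinantal formula for the Chow form with integer coefficients
(Corollary \ref{chow}). We also show that in the function field case no
multiple of $H$ is needed (Theorem \ref{charp}).

The bundle is obtained as the kernel of a map between sums of line bundles on a
finite cover of $X$ lying over $(\PP^1)^n$. Line bundles on $(\PP^1)^n$ were
used in \cite{ES09} to construct supernatural bundles, and in
\cite{Ma23,IMW22,Pin26} to construct sheaves which are close to being Ulrich.
Following the idea of \cite{ACK07}, which goes back to Faltings' criterion for
curves \cite{Fal93}, we reduce exact vanishing on a fibre to the semistability
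of $n$ representations of a quiver. An isoperimetric inequality shows that only
vertical divisors of $X$ could destabilize these representations, and Zariski's
lemma shows that they do not. Finally, the local-global principle for integral
points gives one map which works at all primes.

\medskip

We begin with some linear algebra on $Y=(\PP^1)^n$. Let $\be_1,\dots,\be_n$ be
the standard basis of $\ZZ^n$ and put $\one=\sum\be_j$. We only consider vectors
$b\in\ZZ^n$ with no coordinate equal to $-1$, and we write $i(b)$ for the number
of negative coordinates. For a vector bundle $\cA$ on $Y$ we put:
\[
V_b(\cA)=\HH^{i(b)}(\cA(b)),\qquad V_b=V_b(\cO_Y).
\]
The following vanishing is standard, cf.\ \cite[Section 3]{Pin26}.

\begin{lem}\label{conc}
Let $\cA$ be a vector bundle on $Y$ over a Noetherian ring. If all the $|b_j|$
exceed a constant depending only on $\cA$, then on every fibre the cohomology of
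$\cA(b)$ is concentrated in degree $i(b)$.
\end{lem}

\begin{proof}
Resolve $\cA$ on the left by direct sums of line bundles $\cO_Y(-d\one)$. The
resolution stays exact on fibres. By the K\"unneth formula its first $n+1$
terms, twisted by $b$, have cohomology in degree $i(b)$ only. This gives the
vanishing above degree $i(b)$. The same argument for $\cA^*$ and Serre duality
give the vanishing below that degree.
\end{proof}

Until the end of Lemma \ref{dich} we work over an algebraically closed field
$\bk$. The space $V_b$ is a tensor product of $n$ factors, of dimensions
$\ell_j=|b_j+1|$. The $j$-th factor is the space of polynomials of degree
$<\ell_j$ in one variable if $b_j\ge0$, and the dual of this space if $b_j<0$.

Choose independent indeterminates $y_{j,1},\dots,y_{j,\ell_j}$ for $1\le j\le n$,
which we call \emph{nodes}. Let $K$ be the field generated over $\bk$ by the
nodes, and possibly by further indeterminates. Over $K$, we equip the $j$-th
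factor with the basis of Lagrange polynomials at the nodes if $b_j\ge0$, and
with the basis of evaluations at the nodes if $b_j<0$. For $N\ge1$, this
identifies $V_b^N\otimes K$ with the space of $K^N$-valued functions on the box
$B_b=\prod_j\{1,\dots,\ell_j\}$. We order $B_b$ lexicographically. For a
$\bk$-subspace $U\subset V_b^N$ and $\alpha\in B_b$ put:
\[
U(\alpha)=\{u(\alpha)\mid u\in U\otimes K,\ u(\beta)=0\text{ for all }
\beta<\alpha\}\subset K^N .
\]
Since $U$ is defined over $\bk$, the dimension of $U(\alpha)$ does not depend on
which indeterminates serve as nodes. Let $\Sigma_k(U)$ be the set of $\alpha$
with $\dim U(\alpha)\ge k$, and let $\sigma_k(U)=|\Sigma_k(U)|/|B_b|$. Then
$\sigma_1(U)\ge\dots\ge\sigma_N(U)$, and the \emph{density} of $U$ is:
\[
d(U)=\frac{\dim U}{\dim V_b}=\sum_{k=1}^N\sigma_k(U).
\]
On a line of $B_b$ parallel to $\be_j$, the set $\Sigma_k(U)$ occupies some
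proportion $\xi$. We define $v_j(U)$ by averaging $\xi(1-\xi)$ over these lines
and summing over $k$. The Efron-Stein inequality (cf.\ \cite{Ste86}) says that
the variance of a function on a box is at most the sum over $j$ of its mean
variances along the lines parallel to $\be_j$. For the indicator functions of
the $\Sigma_k(U)$ it gives:
\begin{equation}\label{ES}
\sum_{j=1}^n v_j(U)\ge\sum_{k=1}^N\sigma_k(U)\bigl(1-\sigma_k(U)\bigr).
\end{equation}

\begin{lem}\label{grow}
Let $b'=b+\delta\be_j$, with $\delta>0$ and $i(b')=i(b)$. Put
$\varepsilon=\delta/\max(|b_j+1|,|b'_j+1|)$. If $U\subset V_b^N$ and
$U'\subset V_{b'}^N$ satisfy $\HH^0(\cO_Y(\delta\be_j))\cdot U\subset U'$, then:
\[
d(U')-d(U)\ge\frac{\varepsilon}{2}\max\bigl(v_j(U),v_j(U')\bigr).
\]
\end{lem}

\begin{proof}
Write $\ell=\ell_j$. Fix $k$ and a line parallel to $\be_j$, and let $x$ and
$x'$ be the numbers of points of $\Sigma_k(U)$ and $\Sigma_k(U')$ on it.

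Assume $b_j\ge0$, and take an increasing map
$\iota:\{1,\dots,\ell\}\to\{1,\dots,\ell+\delta\}$, acting on the $j$-th
coordinate. As nodes for $b$ we use the nodes for $b'$ indexed by the image of
$\iota$. Let $g$ be the monic polynomial whose roots are the other $\delta$
nodes. Then $gu$ vanishes outside $\iota(B_b)$, and its value at
$\iota(\alpha)$ is $u(\alpha)$ times a non-zero scalar. So
$\iota(\Sigma_k(U))\subset\Sigma_k(U')$. Letting $\iota$ run over the
translations, we get $x'\ge x+\delta$ as soon as $x>0$.

Assume $b_j<0$, and take an increasing map
$\iota:\{1,\dots,\ell-\delta\}\to\{1,\dots,\ell\}$. As nodes for $b'$ we use the
nodes for $b$ indexed by its image, and $g$ again has the other nodes as roots.
Now $(gu)(\alpha)$ is $u(\iota(\alpha))$ times a non-zero scalar, so
$\iota^{-1}(\Sigma_k(U))\subset\Sigma_k(U')$. A suitable choice of $\iota$ gives
$x'\ge\min(x,\ell-\delta)$.

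In both cases the corresponding proportions satisfy
$\xi'-\xi\ge\varepsilon\xi(1-\xi)$. It follows that
$\xi'(1-\xi')\le\xi(1-\xi)+(\xi'-\xi)\le 2(\xi'-\xi)/\varepsilon$. We conclude by
averaging over the lines and summing over $k$.
\end{proof}

Next we fix the numerical data. We have the partial fraction expansion:
\[
\psi(x)=\prod_{j=1}^n\frac{j-x}{j+\frac12-x}
=1-\sum_{j=1}^n\frac{\gamma_j}{j+\frac12-x},\qquad
\gamma_j=\frac12\prod_{l\ne j}\frac{l-j-\frac12}{l-j}>0 .
\]
Put $\mu_j=\gamma_j/(\frac14+\sum_l\gamma_l)$. Then $\mu_j>0$, $\sum\mu_j<1$,
and the equations $\psi(t)=0$ give:
\begin{equation}\label{limit}
\sum_{j=1}^n\mu_j\Bigl(1+\frac{1}{4(j+\frac12-t)}\Bigr)=1,
\qquad\text{for }1\le t\le n .
\end{equation}
The matrix of this linear system is invertible. Indeed, let $(z_j)$ lie in its
kernel and put $z=\sum z_j$. The function
$z+\frac14\sum z_j/(j+\frac12-x)$ vanishes at $1,\dots,n$, so it equals
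$z\psi(x)$. Thus $z_j=-4z\gamma_j$. Summing over $j$ gives $z=0$, so all the
$z_j$ are zero.

Fix an integer $c>0$ and let $q$ tend to infinity. We put:
\[
\delta=\lfloor q/4\rfloor,\qquad
a^0=\sum_{j=1}^n\bigl(jq+\lfloor q/2\rfloor\bigr)\be_j,\qquad
a^j=a^0+c\one+\delta\be_j\quad(1\le j\le n).
\]
Given $t\in\{1,\dots,n\}$, we write $b^j=a^j-tq\one$ for $0\le j\le n$. All
coordinates of these vectors have order of magnitude $q$, and $i(b^j)=t-1$. We
assume given, for each large $q$, positive numbers $m_j=\mu_j+O(1/q)$.

Let $\cA$ be a vector bundle of rank $r>0$ on $Y$. Let $\fA$ be a space of maps
$\cA\to\cA(c\one)$ containing the multiplications by all sections of
$\cO_Y(c\one)$. A \emph{subrepresentation} of $\cA$ is a collection $U$ of
subspaces $U_j\subset V_{b^j}(\cA)$, for $0\le j\le n$, such that:
\[
\HH^0(\cO_Y(\delta\be_j))\cdot\fA\cdot U_0\subset U_j,
\qquad\text{for }1\le j\le n.
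\]
Its \emph{weight} is:
\[
\theta(U)=\sum_{j=1}^n m_j\dim U_j-\dim U_0 .
\]
We write $\theta(\cA)$ for the weight of the collection of the whole spaces. By
Lemma \ref{conc}, Riemann-Roch and \eqref{limit}, we have
$\theta(\cA)=O(q^{n-1})$.

We need two hypotheses. We call $\fA$ \emph{transitive} if, for each purely
transcendental extension $K$ of $\bk(Y)$, the images under $\fA$ of any non-zero
vector of the generic fibre $\cA\otimes K$ span this fibre. For the second one,
choose $\cL=\cO_Y(c_0\one)^N$ and exact sequences of vector bundles:
\begin{equation}\label{emb}
0\to\cA\to\cL\to\cQ\to0,\qquad 0\to\cA^*\to\cL\to\cQ'\to0.
\end{equation}
We say that $c$ is \emph{large for} $\cA$ if $\cQ^*\otimes\cL(c\one)$ is
globally generated and has no $\HH^1$.

\begin{lem}\label{dich}
Assume that $\fA$ is transitive and $c$ is large for $\cA$. There are $\kappa>0$
and $q_0$ such that, for $q\ge q_0$ and all $t$, each subrepresentation $U$
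satisfies one of the inequalities:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta(U)\ge\kappa\dim U_0$;
\item $\theta(U)\ge\theta(\cA)+\kappa\codim U_0$.
\end{enumerate}
The constants depend only on $n$, $c$, $c_0$, $N$, the numbers $m_j$, the
polynomial $\chi(\cA(b))$, and the bounds of Lemma \ref{conc} for the bundles in
\eqref{emb}.
\end{lem}

\begin{proof}
By Lemma \ref{conc}, the first sequence in \eqref{emb} embeds $V_b(\cA)$ in
$V_{b+c_0\one}^N$ for all the vectors $b$ that we use. We compute densities in
these larger spaces. Put $P=\dim V_{b^0+c_0\one}$, which has order of magnitude
$q^n$, and $w_j=m_j\dim V_{b^j+c_0\one}/P$. Up to $O(1/q)$, the $w_j$ are the
summands of \eqref{limit}. So they have positive limits and
$\sum w_j=1+O(1/q)$. Also:
\[
\theta(U)/P=\sum_j w_j\,d(U_j)-d(U_0).
\]

Put $W=\fA\cdot U_0\subset V_{b^0+c\one}(\cA)$. Lemma \ref{grow}, used once in
each direction, gives $d(W)\ge d(U_0)$. Next we apply it to $W$ and $U_j$, in
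which case $\varepsilon$ is bounded below independently of $q$. Together with
\eqref{ES}, this yields a constant $\kappa_1>0$ such that:
\begin{equation}\label{gain}
\frac{\theta(U)}{P}\ge\bigl(1-O(1/q)\bigr)d(W)-d(U_0)
+\kappa_1\sum_k\sigma_k(W)\bigl(1-\sigma_k(W)\bigr).
\end{equation}
Transitivity enters through the following estimate.

\begin{claim}\label{mix}
We have $\sigma_r(W)\ge\sigma_1(U_0)-O(1/q)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\fB$ be the space of maps $\cL\to\cL(c\one)$ whose restriction to $\cA$
lies in $\fA$. These are matrices of polynomials, of degree at most $c$ in each
variable, and they send $U_0$ into $W$. Since $c$ is large, every element of
$\fA$ extends to an element of $\fB$.

Let $\alpha\in\Sigma_1(U_0)$, and assume $\alpha_j>c$ whenever $b^0_j<0$. This
excludes $O(q^{n-1})$ positions. We derive the nodes for $W$ from those for
$U_0$: we append $c$ new nodes if $b^0_j>0$, and we delete the first $c$ nodes
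if $b^0_j<0$. Let $\alpha'$ be the new position of the point
$y_\alpha=(y_{j,\alpha_j})_j$.

In the $j$-th factor, multiplication by a polynomial $g$ of degree at most $c$
sends the basis vector of index $\alpha_j$ to $g(y_{j,\alpha_j})$ times that of
index $\alpha'_j$, plus vectors of higher index. It sends the basis vectors of
index $>\alpha_j$ into the span of those of index $>\alpha'_j$. Hence, if $u$
vanishes before $\alpha$ and $\varphi\in\fB$, then $\varphi u$ vanishes before
$\alpha'$ and takes the value $\varphi(y_\alpha)u(\alpha)$ there.

Therefore $W(\alpha')$ contains $\varphi(y_\alpha)v$ for all $\varphi\in\fB$,
where $v\ne0$ is a vector of $U_0(\alpha)$. The point $y_\alpha$ is generic in
$Y$, and $K$ is purely transcendental over $\bk(y_\alpha)$. If $v$ lies in the
fibre of $\cA$, the vectors $\varphi(y_\alpha)v$ span this fibre by
transitivity. If it does not, they span $K^N$, because $\fB$ contains all
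sections of the globally generated bundle $\cQ^*\otimes\cL(c\one)$. In both
cases $\alpha'\in\Sigma_r(W)$, and the claim follows.
\end{proof}

We now distinguish three cases. First assume $d(W)\le\frac12$. Then the last sum
in \eqref{gain} is at least $d(W)/2$. As $d(W)\ge d(U_0)$, we get (i) for large
$q$.

Next assume $d(W)>\frac12$ and $d(U_0)\le r-\frac14$. The densities are bounded,
so to get (i) it is enough to bound $\theta(U)/P$ below by a positive constant.
This is clear from \eqref{gain} if $d(W)-d(U_0)\ge\frac18$. Otherwise
$d(U_0)\ge\frac38$ and $d(W)\le r-\frac18$. Then Claim \ref{mix} and the
monotonicity of the $\sigma_k$ give:
\[
\frac{3}{8N}-O(1/q)\le\sigma_r(W)\le1-\frac1{8r},
\]
so the term $k=r$ in \eqref{gain} provides the required constant.

Finally assume $d(U_0)>r-\frac14$. By Serre duality, the annihilator $Z_j$ of
$U_j$ is a subspace of $V_{-b^j-2\cdot\one}(\cA^*)$. We compute its density by
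means of the second sequence in \eqref{emb}. We have $d(Z_0)\le\frac12$ for
large $q$, and the sections of $\cO_Y(c\one+\delta\be_j)$ multiply $Z_j$ into
$Z_0$. We apply Lemma \ref{grow}, first for $c\one$ and then for $\delta\be_j$,
and obtain $d(Z_j)\le d(Z_0)-\frac{\varepsilon}{2}v_j(Z_0)$, with $\varepsilon$
bounded below. Put $P'=\dim V_{-b^0+(c_0-2)\one}$. Using \eqref{ES} once more,
we find $\kappa_2>0$ such that:
\[
\frac{\theta(U)-\theta(\cA)}{P'}
=d(Z_0)-\sum_j\bigl(w_j+O(1/q)\bigr)d(Z_j)
\ge\bigl(\kappa_2-O(1/q)\bigr)d(Z_0).
\]
This gives (ii).
\end{proof}

\medskip

Let us return to $X$. The ring $\HH^0(\cO_X)$ is normal and finite over $R$, so
we may replace $R$ by it. Then the fibres of $X$ are geometrically connected.
The generic fibre is geometrically integral. In characteristic $p$ this holds
because a global field has a single purely inseparable extension of degree $p$,
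and this extension does not embed in the function field of $X$. So only finitely
many primes have a fibre which is not geometrically integral; we call them
\emph{bad}. Below, a \emph{fibre} of $X$ is a geometric fibre over a closed
point.

We use the following theorem of Rumely and Moret-Bailly \cite{Rum86,MB89}.
\begin{enumerate}[label=$(\ast)$]
\item Let $T$ be an open subscheme of a vector bundle over $\Spec R$. If $T$
maps onto $\Spec R$, then it has a point with values in the integral closure
$R'$ of $R$ in a finite extension of its fraction field.
\end{enumerate}
The ring $R'$ is finite and flat over $R$, and is again a ring of $S$-integers.

Let $\rho:Y\to\PP^n$ be the map given by the elementary symmetric functions. It
is finite, flat and generically \'etale in every characteristic, and
$\rho^*\cO(1)=\cO_Y(\one)$. The next lemma is a variant of the Noether
normalization over rings of integers of \cite{CMPT17,GLL15}.

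\begin{lem}\label{proj}
There are an extension $R_1$ of $R$ as in $(\ast)$ and a finite map
$\pi:X_{R_1}\to\PP^n_{R_1}$, with $\pi^*\cO(1)=\cO(H)$, such that
$Z\times_{\PP^n}Y$ is integral for each reduced irreducible component $Z$ of
each fibre.
\end{lem}

\begin{proof}
The point $o=\rho(0,\dots,0)$ has a single preimage in $Y$. It suffices to
arrange that each $Z\to\PP^n$ is finite, and \'etale at some point $z$ above
$o$. Indeed, $Z'=Z\times_{\PP^n}Y$ is then finite, flat and generically \'etale
over $Z$. So $Z'$ is reduced and all its components pass through the only point
above $z$. At this point $Z'$ is \'etale over $Y$, hence smooth, so there is
just one component.

Consider the vector bundle $T_0$ over $\Spec R$ of $(n+1)$-tuples of sections of
$\cO_X(H)$. Away from the bad primes, the tuples without common zeros for which
$\pi$ is \'etale along $\pi^{-1}(o)$ form an open set. By Bertini's theorem, it
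meets the fibre of $T_0$ over each of these primes. We remove from $T_0$ the
closure of the remaining tuples lying over the good primes. The components of
this closure that dominate $\Spec R$ have smaller relative dimension than $T_0$,
so it contains no fibre of $T_0$ over a bad prime. For each bad prime we also
remove a proper closed subset of the fibre of $T_0$, given by Bertini's theorem
for the finitely many components $Z$. Now $(\ast)$ applies to what is left.
\end{proof}

As $X$ is regular, its relative dualizing sheaf $\omega$ is invertible. We put:
\[
\cN=\cO_X\oplus\omega .
\]
This bundle has the slope of a square root of $\omega$, which is the slope
suggested by theta divisors of reducible curves, cf.\ \cite{Bea77}. Let
$X'=X_{R_1}\times_{\PP^n}Y$. The projections $X'\to X$ and $f:X'\to Y_{R_1}$ are
finite and flat. Let $\cN'$ be the pull-back of $\cN$ to $X'$, write
$\cN'(b)=\cN'\otimes f^*\cO_Y(b)$, and put $\cA=f_*\cN'$.

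Let $F$ be a fibre, with base field $\bk$. It is the special fibre of the
regular scheme $\cX$ obtained from $X$ by strict henselization of $R$ at a
prime. We write it as a divisor $F=\sum f_\nu F_\nu$ on $\cX$. For a divisor
$0\le\Delta\le F$ we consider the subsheaf:
\[
\cM_\Delta=\cN(-\Delta)/\cN(-F)\subset\cN|_F .
\]
If $\Delta+F_\nu\le F$, we call the quotient
$\cM_\Delta/\cM_{\Delta+F_\nu}=\cN(-\Delta)|_{F_\nu}$ the \emph{layer}
$(\Delta,\nu)$. All these sheaves $\cM$ are Cohen-Macaulay of dimension $n$,
being vector bundles on Cartier divisors of $\cX$. So $\rho^*\pi_*\cM$ is a
vector bundle on $Y_\bk$, which for $\cM=\cN|_F$ is the restriction of $\cA$.
When we speak of subrepresentations of $\cM$, or of $\theta(\cM)$, we refer to
this bundle.

We now choose $c$ so that the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item The bundle $f_*\cEnd(\cN')(c\one)$ on $Y_{R_1}$ is globally generated.
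\item The integer $c$ is large for the restriction of $\cA$ to every fibre, and
for all layers of the bad fibres.
\item For each bad fibre $F$ and each $0\le\Theta\le F$, the line bundle
$\cO_\cX(cH-\Theta)$ is globally generated.
\end{enumerate}
For the first part of (b), we choose the sequences \eqref{emb} for $\cA$ over
$R_1$ and use Serre's vanishing theorem.

Let $\fA=\HH^0(\cEnd(\cN')(c\one))$. On a fibre, $\fA\otimes\bk$ preserves the
subbundles $\rho^*\pi_*\cM_\Delta$, so it acts on the layers. This action is
transitive. Indeed, by Lemma \ref{proj}, the generic fibre of a layer is a vector
space of dimension $2$ over the function field of $F_\nu\times_{\PP^n}Y$. By
(a), the $\bk(Y)$-span of $\fA$ is the algebra of all its endomorphisms over
this field. Both facts persist after a purely transcendental extension of
$\bk(Y)$.

It remains to choose the numbers $m_j$. We define them by the linear system:
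\begin{equation}\label{weights}
\sum_{j=1}^n m_j\,\chi\bigl(\cA(a^j-tq\one)\bigr)=\chi\bigl(\cA(a^0-tq\one)\bigr),
\qquad\text{for }1\le t\le n,
\end{equation}
where the Euler characteristics are computed on any fibre. After dividing each
equation by its right-hand side, the coefficients differ from those of
\eqref{limit} by $O(1/q)$. So for large $q$ there is a unique solution, which is
rational, and $m_j=\mu_j+O(1/q)$. In particular $m_j>0$, and $m=\sum m_j$ tends
to a limit smaller than $1$. By construction, $\theta(\cN|_F)=0$ for all $t$ and
all fibres $F$.

\begin{lem}\label{zar}
Let $F$ be a fibre and $0\le\Delta\le F$. Then $\theta(\cM_\Delta)\ge0$ for all
$t$, provided that $q$ is large.
\end{lem}

\begin{proof}
For a coherent sheaf $\cM$ on $F$, let $\tau(\cM)$ be the coefficient of
$x^{n-1}/(n-1)!$ in $\chi(\cM(xH))$. The dualizing sheaf of $\Delta$ is
$\omega_\Delta=\omega(\Delta)|_\Delta$, and Serre duality gives
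$\tau(\omega_\Delta)=-\tau(\cO_\Delta)$. Hence:
\[
\tau(\cN|_\Delta)=\tau(\cO_\Delta)+\tau(\omega_\Delta(-\Delta))
=-\Delta^2H^{n-1}.
\]
Since $F$ is principal, we get $\tau(\cN|_F)=0$ and
$\tau(\cM_\Delta)=\Delta^2H^{n-1}$. For $\nu\ne\nu'$, the number
$F_\nu F_{\nu'}H^{n-1}$ is non-negative, and it is positive when the two
components meet. Also, $F$ is connected. So Zariski's lemma says that
$\tau(\cM_\Delta)<0$, unless $\Delta$ is a rational multiple of $F$.

Consider the polynomial:
\[
p_\cM(x)=\chi\bigl((\rho^*\pi_*\cM)(a^0+x\one)\bigr)
-\sum_j m_j\,\chi\bigl((\rho^*\pi_*\cM)(a^j+x\one)\bigr).
\]
For $\cM=\cM_\Delta$, Lemma \ref{conc} gives $\theta(\cM)=(-1)^tp_\cM(-tq)$. Let
$D$ be the rank of $\cA$, and write $p$ for the polynomial of $\cN|_F$. By
\eqref{weights} we have:
\[
p(x)=D(1-m)(x+q)(x+2q)\cdots(x+nq).
\]
Let $h$ be the hyperplane class of $\PP^n$. We can write
$\ch(\pi_*\cM)=\ch(\pi_*(\cN|_F))\sum_k\lambda_kh^k$, where the rational numbers
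$\lambda_k$ do not depend on $q$. By Riemann-Roch, the operator
$\sum\lambda_k(d/dx)^k$ takes $p$ to $p_\cM$, and it takes the Hilbert
polynomial of $\cN|_F$ to that of $\cM$. The second fact gives
$\tau(\cM)=\lambda_1D$. Since $p(-tq)=0$, the first one now gives:
\[
\theta(\cM_\Delta)=-\tau(\cM_\Delta)\,(1-m)\,(t-1)!\,(n-t)!\,q^{n-1}+O(q^{n-2}).
\]
This is positive for large $q$ when $\Delta$ is not a rational multiple of $F$.

In the remaining case, $\Delta$ and $F$ are integer multiples of a divisor
$\Delta_1$, and $\cO_\cX(\Delta_1)$ is a torsion line bundle. Both $\cM_\Delta$
and $\cN|_F$ are filtered by sheaves $\cN(-k\Delta_1)|_{\Delta_1}$, and these
all have the same Hilbert polynomial. So $\lambda_k=0$ for $k>0$, and
$\theta(\cM_\Delta)=0$.
\end{proof}

The next lemma says that the subsheaves $\cM_\Delta$ are the only possible
source of instability.

\begin{lem}\label{ss}
There is $q_0$ such that, for $q\ge q_0$, for all $t$ and for all fibres $F$,
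every subrepresentation $U$ of $\cN|_F$ satisfies $\theta(U)\ge0$.
\end{lem}

\begin{proof}
An integral fibre has a single layer, of weight zero, so Lemma \ref{dich} gives
the result. The bound on $q$ is the same for all these fibres, since we chose
\eqref{emb} over $R_1$. We may therefore fix one of the finitely many bad fibres
$F$.

Suppose $\theta(U)<0$. By Lemma \ref{conc}, the functors
$V_{b^j}(\rho^*\pi_*-)$ are exact on the sequences defining the layers. So, by
intersection and projection, $U$ induces a subrepresentation $U^{\Delta,\nu}$ of
each layer. Along any maximal chain of divisors from $0$ to $F$, the weights of
these subrepresentations add up to $\theta(U)$.

We call the layer $(\Delta,\nu)$ \emph{thin} if $U^{\Delta,\nu}$ satisfies
inequality (i) of Lemma \ref{dich}. Otherwise it satisfies (ii), and we call it
\emph{thick}. In both cases $\theta(U^{\Delta,\nu})\ge-O(q^{n-1})$. Each layer
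occurs in some maximal chain and $\theta(U)<0$, so in fact
$\theta(U^{\Delta,\nu})=O(q^{n-1})$. Inequalities (i) and (ii) then give, with
constants independent of $U$:
\begin{align}
\dim U^{\Delta,\nu}_j&=O(q^{n-1})\quad\text{for }0\le j\le n,
&&\text{if the layer is thin;}\label{thin}\\
\codim U^{\Delta,\nu}_0&=O(q^{n-1}),
&&\text{if the layer is thick.}\label{thick}
\end{align}

\begin{claim}\label{mono}
Let $q$ be large. If the layer $(\Delta,\nu)$ is thick, then so is every layer
$(\Delta',\nu)$ with $\mult_{F_\nu}\Delta'\ge\mult_{F_\nu}\Delta$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Theta$ be the positive part of $\Delta'-\Delta$. By (c) there is a section
$s$ of $\cO_\cX(cH)$ vanishing on $\Theta$, whose order along $F_\nu$ is exactly
$\mult_{F_\nu}\Theta$. By flat base change, $s$ is a linear combination of
sections defined over $R$. So multiplication by $s|_F$ comes from
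$\fA\otimes\bk$.

This multiplication sends $\cM_\Delta$ to $\cM_{\Delta'}(cH)$, and
$\cM_{\Delta+F_\nu}$ to $\cM_{\Delta'+F_\nu}(cH)$. The induced map of layers is
an isomorphism at the generic point of $F_\nu$. Hence it is injective, and its
cokernel has support of dimension at most $n-1$. After applying $\rho^*\pi_*$
and twisting by $b^0$, this cokernel has cohomology of dimension $O(q^{n-1})$.
So the induced map on $V_{b^0}$ has a kernel of dimension $O(q^{n-1})$.

By \eqref{thick}, the dimension of $s\cdot U_0^{\Delta,\nu}$ has order of
magnitude $q^n$. The space $U_1^{\Delta',\nu}$ contains
$\HH^0(\cO_Y(\delta\be_1))\cdot s\cdot U_0^{\Delta,\nu}$, so by Lemma \ref{grow}
its dimension has order of magnitude $q^n$ too. In view of \eqref{thin}, the
layer $(\Delta',\nu)$ is not thin.
\end{proof}

By the claim, there is a divisor $0\le\Delta_0\le F$ such that $(\Delta,\nu)$ is
thick exactly when $\mult_{F_\nu}\Delta\ge\mult_{F_\nu}\Delta_0$. Take a maximal
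chain passing through $\Delta_0$. Its layers between $0$ and $\Delta_0$ are
thin, so they contribute non-negative terms to $\theta(U)$. Its layers between
$\Delta_0$ and $F$ are thick, so each of them contributes at least its own
weight. Thus $\theta(U)\ge\theta(\cM_{\Delta_0})$, which is non-negative by
Lemma \ref{zar}. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $q\ge q_0$. For a positive integer $M$ such that all the $Mm_j$ are
integers, consider the maps:
\[
\varphi:\cN'(a^0)^{M}\to\bigoplus_{j=1}^n\cN'(a^j)^{Mm_j}.
\]
They form a projective $R_1$-module, which we view as a vector bundle $T_M$ over
$\Spec R_1$. Let $T_M^\circ$ be the set of points at which $\varphi$ is
surjective and, for $1\le t\le n$, the twist of $\varphi$ by $-tq\one$ is
bijective on cohomology. This set is open, by properness and semicontinuity.

We recall the relevant fact about an acyclic quiver over an algebraically closed
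field. If a representation has weight zero and all its subrepresentations have
non-negative weight, then some semi-invariant belonging to a positive multiple
of the weight does not vanish on it \cite{Kin94}. These semi-invariants are
spanned by determinants \cite{DW00}. When the quiver has one source, with space
$S_0$, and $n$ sinks, with spaces $S_j$, the conclusion for our weight reads as
follows. For some $M$ there is a bijection $S_0^M\to\bigoplus S_j^{Mm_j}$ whose
blocks are linear combinations of the arrows.

We apply this on a fibre, with $S_j=V_{b^j}(\cA\otimes\bk)$ and with the arrows
given by $\HH^0(\cO_Y(\delta\be_j))\cdot\fA$. The hypotheses are \eqref{weights}
and Lemma \ref{ss}. So for each $t$ we find $M$ and a point of $T_M\otimes\bk$
satisfying the condition at $t$. By taking direct sums, the same is true for all
multiples of $M$. Moreover, by (a), the sheaf of homomorphisms between the two
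bundles is generated by the sections defined over $R_1$. Hence a general
$\varphi$ is surjective once the difference of ranks $2M(1-m)$ is at least $n$.
Since $T_M\otimes\bk$ is irreducible, it meets $T_M^\circ$ for all sufficiently
divisible $M$.

The image of $T_M^\circ$ in $\Spec R_1$ is open, and it can only grow when $M$
is replaced by a multiple. So this image is all of $\Spec R_1$ for a suitable
$M$. By $(\ast)$ we get a point $\varphi\in T_M^\circ(R_2)$, where $R_2$ is
finite and flat over $R_1$.

The kernel $\cE'$ of $\varphi$ is a non-zero vector bundle on $X'_{R_2}$. For
$1\le t\le n$, the bundle $\cE'(-tq\one)$ has no cohomology on any fibre, hence
no cohomology at all. The map $X'_{R_2}\to X$ is finite and flat, and it pulls
$\cO_X(H)$ back to $f^*\cO_Y(\one)$. So the direct image of $\cE'$ on $X$ is an
Ulrich bundle for $qH$.
\end{proof}

\medskip

Now take $R=\ZZ$ and put $V=\HH^0(\cO_X(qH))$. The Chow form of $(X,qH)$ is the
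irreducible polynomial in the coordinates of $n+1$ elements of $V$ which
vanishes when they have a common zero on the generic fibre. We normalize it to
have coprime integer coefficients, so it is defined up to sign.

\begin{corol}\label{chow}
For $q\ge q_0$, a positive power of the Chow form of $(X,qH)$ equals, up to
sign, the determinant of a matrix whose entries are linear forms with integer
coefficients in the Pl\"ucker coordinates.
\end{corol}

\begin{proof}
We carry out the construction of \cite{ESW03} over $\ZZ$. Let $\cE$ be Ulrich
for $qH$, and let $\cU$ be the tautological subbundle of rank $n+1$ on the
Grassmannian $G$ of $V$. On $X\times G$ we have the Koszul complex with terms
$\cE(-kqH)\boxtimes\wedge^k\cU$, for $0\le k\le n+1$. Since $\cE$ is Ulrich on
each fibre, the direct image of this complex on $G$ is the cone of a map of
vector bundles:
\[
\HH^n\bigl(\cE(-(n+1)qH)\bigr)\otimes\wedge^{n+1}\cU\to\HH^0(\cE)\otimes\cO_G,
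\]
and its formation commutes with base change. This map is a matrix of integral
linear forms in the Pl\"ucker coordinates.

At a geometric point of $G$ where the $n+1$ sections have no common zero, the
Koszul complex is exact, so the matrix is square and invertible there. Over
$\QQ$, its determinant is therefore a constant times a power of the Chow form.
Such points exist in every characteristic, so no prime divides the determinant.
By Gauss' lemma the constant is $\pm1$.
\end{proof}

In the function field case we can dispense with the multiple by using direct
images under Frobenius, as was done over a field in \cite{Ma23,Pin26}.

\begin{thm}\label{charp}
Let $X$ be a connected regular scheme, flat and projective of positive relative
dimension over a smooth affine curve over a finite field. Then $X$ carries an
Ulrich bundle for every very ample divisor $H$.
\end{thm}

\begin{proof}
Let $p$ be the characteristic. Take $q=p^e\ge q_0$ and an Ulrich bundle $\cE$
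for $qH$. The $e$-th power $\Phi$ of the absolute Frobenius of $X$ is finite and
flat, so $\Phi_*\cE$ is a vector bundle. By the projection formula,
$(\Phi_*\cE)(-tH)$ has the same cohomology groups as $\cE(-tqH)$.
\end{proof}

\begin{rmk}
Over number rings one cannot take $q_0=1$ in general. The surfaces of
\cite{Ang26} built from the Hesse arrangement are defined over number fields.
They have smooth models over rings of $S$-integers, and these models carry no
Ulrich bundle for the given polarization. The case $n=1$ is different: Theorem
\ref{main} gives a vector bundle without cohomology on any regular arithmetic
surface, and its twist by $H$ is Ulrich for every very ample $H$.
\end{rmk}

\begin{rmk}
We have not bounded the rank of our bundles, which depends on the degrees of the
extensions provided by $(\ast)$. The regularity of $X$ ensures that $\omega$ is
invertible and that the components of the fibres are Cartier divisors. We do not
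know whether Theorem \ref{main} holds for all normal Cohen-Macaulay $X$. Nor do
we know whether it holds over rings such as $\mathbb C[x]$, where $(\ast)$ fails
and the proof of Lemma \ref{proj} already breaks down.
\end{rmk}

\end{document}
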